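# Abhyankar's lemma for wild ramification of bounded order

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a smooth variety $X$ over a $p$-adic field and an integer $N$, we show that one finite étale cover of $X$ makes tame all geometric Galois covers whose wild inertia groups have order at most $N$. For curves this cover depends only on the topological type, and it also tames de Jong covering spaces with discrete Galois group under the same bound. In addition, we prove that all these finite covers are defined over tame extensions of a single $p$-adic field. In particular, the fields of moduli of all three-point covers with Sylow $p$-subgroups of bounded order generate a field with finite wild inertia at $p$.

## 1. Introduction

Tame coverings of a $p$-adic space are fairly well understood. They can be studied on the special fibre of a model [ALY2], and for quasi-compact quasi-separated rigid spaces over $\mathbf C_p$ they have a topologically finitely generated fundamental group [AHLS]. Wild coverings behave much worse. For instance, Achinger, Lara and Youcis [ALY1] use infinitely many Artin–Schreier covers to show that the covering spaces of de Jong [dJ1] are not local for the admissible topology. In this paper we determine exactly when the wild ramification of a family of covers of a smooth variety can be removed by one finite base change.

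**Removing wild ramification.** Abhyankar's lemma says that tame ramification of bounded order disappears over a single extension. For wild ramification the analogous local statement is false. The covers $z^p=1+at$ of the closed unit disc, for $|a|<1$, define infinitely many different characters of the wild inertia group of the Gauss point, so no finite cover makes them all tame. Our first result says that the statement does hold globally. Wild inertia groups are taken at all points of the Berkovich analytification.

**Theorem 1** (See Theorem 4.4.1). *Let $X$ be a smooth geometrically connected variety over a finite extension of $\mathbf Q_p$, and let $N\geq1$. There is a connected finite étale cover of $X_{\mathbf C_p}$ over which every finite étale Galois cover of $X_{\mathbf C_p}$ with wild inertia groups of order at most $N$ becomes tame.*

Conversely, a cover which is tame over a Galois cover of degree $d$ has wild inertia groups of order at most $d$. So the hypothesis is necessary as well as sufficient. It holds whenever the Sylow $p$-subgroups of the Galois groups have bounded order, and it puts no bound on the degree. For example, it holds for all covers with group $\mathrm{PSL}_2(\mathbf F_q)$, where $q$ is prime to $p$ and $v_p(q^2-1)$ is bounded.

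Theorem 1 rests on a statement about curves which is uniform in the curve and in the ground field.

**Theorem 2** (See Theorem 3.3.1). *There is a number $B=B(g,n,p,N)$ with the following property. Let $X$ be a hyperbolic curve of type $(g,n)$ over a complete algebraically closed extension of $\mathbf Q_p$. Every finite étale Galois cover of $X$ with wild inertia groups of order at most $N$ has the same wild ramification, at every point, as some finite étale Galois cover of degree at most $B$.*

Thus only finitely many patterns of wild ramification of bounded order occur on a given curve. On projective curves this extends to de Jong covering spaces with discrete Galois group (Corollary 3.4.1).

The idea of replacing a cover by a simpler one with the same wild part goes back to Raynaud's auxiliary covers [Ra]. Those have extra branch points, whose position is hard to control [We], [Ob2]. The cover in Theorem 2 has no extra branch points. We construct it on each component of the stable reduction by a noetherian induction in characteristic $p$, and then glue.

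**Fields of definition.** Consider a Galois cover of $\mathbf P^1\setminus\{0,1,\infty\}$ with group $G$. Beckmann [Be] showed that $p$ is unramified in its field of moduli if $p\nmid|G|$. Wewers [We], building on [Ra], showed that $p$ is at most tamely ramified if $p^2\nmid|G|$. For cyclic Sylow $p$-subgroups, Obus bounded the wild monodromy [Ob3] and, under further hypotheses, the higher ramification of the field of moduli [Ob1], [Ob2]. We obtain a result for arbitrary Sylow subgroups and in every dimension, which controls all the covers at once.

**Theorem 3** (See Theorem 4.4.1 and Corollary 4.4.2). *Let $X$ and $N$ be as in Theorem 1. There is a finite extension $L$ of the ground field such that each of the covers in Theorem 1 is defined, with its Galois action, over a tamely ramified extension of $L$.*

*In particular, for every $a$, the compositum of the fields of moduli of all three-point covers whose monodromy group has order not divisible by $p^{a+1}$ has finite wild inertia groups at $p$.*

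Unlike the results just quoted, ours are not explicit: the proof gives no value for $B$ or for the degree of $L$. It also uses fibrations by algebraic curves. It therefore does not apply to non-algebraic proper rigid spaces, and does not address the expected finite generation of their fundamental groups [AHLS, §1].

### Notation and conventions

A *non-archimedean field* is a complete rank one valued extension of $\mathbf Q_p$. For such a field $F$, we write $C_F$ for its completed algebraic closure and $P_F\subseteq\operatorname{Gal}(\overline F/F)$ for its wild inertia group, which is pro-$p$. We call $F$ *tamely closed* if $P_F$ is the whole Galois group. The completion $F^t$ of the maximal tame extension of $F$ is tamely closed, with Galois group $P_F$.

A *cover* is a finite étale morphism, and a *$G$-cover* is a torsor under a finite group $G$. Let $Y\to X$ be a cover of a variety or analytic space over $F$. For a non-archimedean field $F'\supseteq F$ and $x\in X(F')$, let $R_x(Y)\subseteq P_{F'}$ be the kernel of the action on the geometric fibre over $x$. Put
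$$w(Y/X)=\sup_x\,[P_{F'}:R_x(Y)].$$
It is enough to consider Berkovich points $x$, with $F'=\mathcal H(x)$. The number $w$ does not increase under pullback.

We say that $Y$ is *tame* if $w(Y/X)=1$, and *tame over* $X'\to X$ if its pullback to $X'$ is tame. When $X'$ is a Galois cover, the latter means that $R_x(X')\subseteq R_x(Y)$ for all $x$. Two covers *have the same wild ramification* if their groups $R_x$ agree.

Curves are smooth and geometrically connected. A curve of type $(g,n)$ has genus $g$ and $n$ punctures, and is *hyperbolic* if $\chi=2-2g-n$ is negative. We use freely that in characteristic zero the geometric fundamental group of a variety is topologically finitely generated and invariant under extension of algebraically closed fields. Finally, $\ell\geq3$ is a fixed prime different from $p$, and $\widehat{\mathbf Z}'$ is the prime-to-$p$ completion of $\mathbf Z$.

## 2. Covers of curves in characteristic $p$

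In this section we prove the analogue of Theorem 2 over an algebraically closed field $k$ of characteristic $p$. Here tame and wild refer to ramification at the punctures, and *bounded* means bounded in terms of $p$, $N$ and $c$ only.

### 2.1. An auxiliary cover

**Definition 2.1.1.** A connected Galois cover $Y\to X$ of $k$-curves is *$(N,c)$-bounded* if its wild inertia groups have order at most $N$ and
$$0<-\chi(Y)/\deg(Y/X)\leq c .$$

Two connected Galois covers of $X$ have the same wild ramification if, at each puncture, the wild inertia group acts on them with the same kernel. Their compositum is then tame over both. Hence they have the same universal tame cover and, by the Riemann–Hurwitz formula, the same ratio $\chi/\deg$.

We first remove the wild ramification at the cost of new branch points.

**Lemma 2.1.2.** *Let $Y\to X$ be $(N,c)$-bounded, and let $\overline X$ be the smooth compactification of $X$. The genus and the number of punctures of $X$ are bounded. There is a branched Galois cover $A\to\overline X$, of bounded degree and genus, over which $Y$ is tamely ramified.*

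*Proof.* Let $L/k((t))$ be the local extension at a puncture $x$. Its group is $P\rtimes T$, with $|P|\leq N$ and $T$ cyclic of order prime to $p$. The centralizer of $P$ in $T$ is a central subgroup. Its fixed field $L'$ has degree at most $N\cdot N!$ over $k((t))$, and $L/L'$ is tame.

Put $\lambda_x=(\delta+1)/[L:k((t))]$, where $\delta$ is the exponent of the different. Then $\lambda_x\geq1$. Since $L/L'$ is tame, the same formula for $L'$ gives the same number. The Riemann–Hurwitz formula reads
$$-\chi(Y)/\deg(Y/X)=2g(\overline X)-2+\sum_x\lambda_x .$$
This bounds the genus, the number of punctures, and the differents of the fields $L'$.

By Riemann–Roch, we can take the uniformizer $t$ to be a rational function of bounded degree on $\overline X$. The field $L'$ is generated by a root of an Eisenstein polynomial over $k[[t]]$ whose degree and discriminant valuation are bounded. By Krasner's lemma we may truncate its coefficients at a bounded order. Each root of the truncated polynomial generates over $k(t)$ the function field of a plane curve of bounded degree.

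Let $k(A)$ be obtained from $k(X)$ by adjoining all roots of these polynomials, for all $x$. It is Galois of bounded degree over $k(X)$, and its completions contain the fields $L'$. It is a compositum of boundedly many subfields of bounded genus and bounded index. So its genus is bounded, by Castelnuovo's inequality [St, Theorem 3.11.3]. ∎

### 2.2. Bounding the degree

The following observation lets us read off wild ramification from fixed points.

**Lemma 2.2.1.** *Let a product $G\times H$ of finite groups act on a set. Let $y$ be a point whose stabilizer in $G$ has order prime to $p$. Suppose that $(g,h)$ fixes $y$ and that $g$ has $p$-power order. Then $g=1$ if and only if $h$ fixes the orbit $Gy$ pointwise.*

*Proof.* If $g=1$, then $h$ fixes $y$ and commutes with $G$. Conversely, if $h$ fixes $y$, then so does $g$, which forces $g=1$. ∎

**Proposition 2.2.2.** *Every $(N,c)$-bounded cover $Y\to X$ has the same wild ramification as a connected Galois cover $Z\to X$ of bounded degree.*

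In the language of [KP], this bounds the degree needed to realize the wild part of a geometric branch datum.

*Proof.* Take $A$ as in Lemma 2.1.2, with group $H$. Let $\Sigma_0\subseteq A$ be the preimage of the punctures of $X$. Enlarge it to an $H$-stable set $\Sigma$ of bounded size which has at least three elements and contains all ramification points. For $a\in\Sigma$, let $H_a$ be its stabilizer and $P_a$ the Sylow $p$-subgroup of $H_a$.

There are finitely many possibilities for the genus of $A$, the group $H$ and the $H$-sets $\Sigma_0\subseteq\Sigma$, so we fix them. Pointed curves of a given hyperbolic type form a separated Deligne–Mumford stack of finite type. Hence there are an $\mathbf F_p$-scheme $S$ of finite type and a smooth proper curve $\mathcal A\to S$ with the following properties. It carries an action of $H$ and an equivariant marking by $\Sigma$, the action is free away from the marking, and every such object over an algebraically closed field is a geometric fibre.

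Let $s$ be a geometric point of $S$. Let $V$ be a $G$-cover of $(\mathcal A_s\setminus\Sigma)/H$ whose pullback $W$ to $\mathcal A_s\setminus\Sigma$ is tame. The group $G\times H$ acts on the set $\partial W$ of punctures of $W$. Write $\partial_aW$ for those lying over $a$. Given subgroups $Q_a\subseteq P_a$ for $a\in\Sigma_0$, call $V$ a *solution at $s$* if

1. for $a\in\Sigma\setminus\Sigma_0$, the group $G$ acts freely on $\partial_aW$, and $H_a$ acts trivially;
2. for $a\in\Sigma_0$, the kernel of the action of $P_a$ on $\partial_aW$ is $Q_a$.

Condition (1) says that $V$ is unramified at the image of $a$. By Lemma 2.2.1, condition (2) says that an element of the wild inertia group at the image of $a$ acts trivially on $V$ exactly when it maps into $Q_a$. Thus $Y$ gives a solution for a suitable family $(Q_a)$. A connected component of any other solution at the same point, for the same family, extends to a cover of $X$ with the same wild ramification as $Y$.

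There are finitely many families $(Q_a)$, so we fix one. It remains to prove the following assertion for $S'=S$:

> There is a number $b$ such that every geometric point of $S'$ which has a solution has one with $|G|\leq b$.

We prove it for all reduced closed subschemes $S'\subseteq S$, by noetherian induction. We may assume that $S'$ is irreducible, with generic point $\eta$, and that some geometric point $s$ of $S'$ has a solution.

First we produce a solution over $\eta$. Choose a complete discrete valuation ring $R$ with algebraically closed residue field, and a map $\operatorname{Spec}R\to S'$ whose closed point factors through $s$ and whose generic point maps to $\eta$. By Grothendieck's specialization theorem [SGA1, XIII, §2], restriction is an equivalence from tame covers of $\mathcal A_R\setminus\Sigma$ to tame covers of its closed fibre. So $W$ lifts together with its action of $G\times H$. By the relative form of Abhyankar's lemma [SGA1, XIII, 5.5], the lift is the complement of a finite étale divisor in a smooth proper $R$-curve. The $(G\times H)$-set $\partial W$ is therefore the same in both geometric fibres. This gives a solution at a geometric point over $\eta$.

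That solution, with its compactification and its punctures, spreads out over a dominant $S'$-scheme of finite type. Every geometric point of some dense open subset of $S'$ lifts to this scheme, and so has a solution with one fixed group $G$. The induction hypothesis applies to the complement. ∎

We will also need the following well-known fact.

**Lemma 2.2.3.** *Let $Z$ be a $k$-curve. Every extension of the tame fundamental group $\pi_1^t(Z)$ by a finite $p$-group splits.*

*Proof.* A Sylow $p$-subgroup of $\pi_1^t(Z)$ is the inverse limit of the maximal pro-$p$ quotients of the open subgroups containing it. Each such quotient is the pro-$p$ fundamental group of a proper curve, which is free by a theorem of Shafarevich. Hence $\operatorname{cd}_p\pi_1^t(Z)\leq1$, and the claim follows from [Se1, I, §3.4]. ∎

## 3. Covers of $p$-adic curves

In this section we prove Theorem 2. We fix an algebraically closed non-archimedean field $C$ with residue field $k$, a hyperbolic $C$-curve $X$ of type $(g,n)$, and a connected $G$-cover $Y\to X$ with $w(Y/X)\leq N$. Now *bounded* means bounded in terms of $g,n,p,N$.

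### 3.1. The action on the stable reduction

Let $\mathcal Y$ be the stable model of the compactification of $Y$, marked by the punctures. Its skeleton has a vertex for each component of $\mathcal Y_k$, and an edge for each node and each marked point. For a vertex $v$, let $Y_v$ be the corresponding component with its nodes and marked points removed. This is a hyperbolic $k$-curve, and
$$\chi(Y)=\sum_v\chi(Y_v).\tag{3.1.1}$$
The complement of the vertices in $Y^{\rm an}$ is a disjoint union of open discs, one for each $k$-point of each $Y_v$, and of open annuli or punctured discs $A_e$, one for each edge $e$.

Let $D_v$ and $D_e$ be the stabilizers in $G$, and let $I_v\subseteq D_v$ be the kernel of the action on $Y_v$. The next lemma is essentially [Ra, Proposition 2.4.11]. We include a proof in the generality we need.

**Lemma 3.1.1.**

(a) *The group $I_v$ is a $p$-group of order at most $N$, and $D_v/I_v$ acts freely on $Y_v$.*

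(b) *No element of $G$ reverses an edge.*

(c) *Every $p$-subgroup of $D_e$ has order at most $N$.*

*Proof.* Let $\xi\in Y^{\rm an}$ be any point of type 2, with stabilizer $D$ and inertia group $I$. The value group at the image of $\xi$ is divisible. So $I$ equals the wild inertia group, and $|I|\leq N$.

Suppose that $h\in D\setminus I$ stabilizes an open disc attached to $\xi$, with coordinate $z$. The function $t=\prod_{i\in I}i^*z$ reduces to $z^{|I|}$, so it is a coordinate on the quotient of the disc by $I$. The series $h^*t-t\in\mathcal O_C[[z]]$ reduces to $(h^*z-z)^{|I|}$. This reduction is non-zero and has no constant term. By Weierstrass preparation, $h^*t-t$ vanishes at a point of the disc. So $h$ preserves an $I$-orbit in $Y(C)$, contradicting the freeness of the action. Taking $\xi=v$ proves (a).

An element reversing an edge fixes its midpoint. It acts on the residue curve $\mathbf G_m$ of the midpoint by $z\mapsto a/z$, which has a fixed point. This contradicts the previous paragraph, and proves (b).

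By (b), the group $D_e$ fixes $e$ pointwise. At a type 2 point of $e$ it acts on the residue curve $\mathbf G_m$ through $k^\times$. So its $p$-subgroups lie in the inertia group of that point, which proves (c). ∎

Put $X_v=Y_v/(D_v/I_v)$. Dividing (3.1.1) by $-|G|$ gives
$$\sum_{v\bmod G}\frac{-\chi(Y_v)}{|D_v|}=2g-2+n .$$
All terms are positive. Together with Lemma 3.1.1, this shows that each cover $Y_v\to X_v$ is $(N,c)$-bounded, with $c=N(2g-2+n)$.

### 3.2. The groups attached to vertices and edges

For each vertex $v$, let the *star* $V_v\subseteq Y^{\rm an}$ be the union of $v$, the discs attached to $v$, and a short open annulus at each end of an edge at $v$. We choose the stars to be disjoint and permuted by $G$.

By [ABBR, Theorem 6.18], every connected tame cover of $Y_v$ lifts to a cover of $V_v$ which is split over the discs and is of Kummer type over the annuli. The lift is unique up to unique isomorphism. Let $\widetilde Y_v$ be the universal tame cover of $Y_v$, and let $\widetilde V_v$ be its lift. By uniqueness, the automorphisms of $\widetilde V_v$ lifting elements of $D_v$ form the group
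$$E_v=D_v\times_{D_v/I_v}\operatorname{Gal}(\widetilde Y_v/X_v).$$
Thus $\widetilde V_v$ is an $E_v$-torsor over the open subset $V_v/D_v$ of $X^{\rm an}$, and there is an exact sequence
$$1\to I_v\to E_v\to\operatorname{Gal}(\widetilde Y_v/X_v)\to1 .$$

For an edge $e$, let $\widetilde A_e$ be the tower obtained by extracting all prime-to-$p$ roots of a coordinate on $A_e$. It does not depend on the coordinate. It is a torsor over $A_e/D_e$ under the group $E_e$ of automorphisms lifting elements of $D_e$.

Consider an end of $e$ at a vertex $v$. As $Y_v$ is hyperbolic, its tame inertia groups are isomorphic to $\widehat{\mathbf Z}'$. So over this end, every component of $\widetilde V_v$ is a copy of the restriction of $\widetilde A_e$. This identifies $E_e$, up to conjugacy, with the stabilizer in $E_v$ of a puncture of $\widetilde Y_v$. In particular
$$E_e=P_e\rtimes T_e,\qquad T_e\simeq\widehat{\mathbf Z}',$$
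where $P_e$ maps isomorphically onto the Sylow $p$-subgroup of $D_e$.

An open normal subgroup of $E_e$ which meets $P_e$ trivially has order prime to $p$, so it lies in every complement $T_e$. It is therefore the group $T_e^m$ of $m$-th powers, for some $m$ prime to $p$. In particular, it is determined by its index.

**Proposition 3.2.1.** *There is an integer $m$, prime to $p$ and depending only on $g,n,p,N$, with the following property. Each $E_v$ has an open normal subgroup $U_v$ of bounded index such that $U_v\cap I_v=1$, and such that $U_v\cap E_e=T_e^m$ for every end of an edge $e$ at $v$.*

*Proof.* We first avoid the wild groups. Apply Proposition 2.2.2 to $Y_v\to X_v$, obtaining $Z\to X_v$. Then $\widetilde Y_v$ is also the universal tame cover of $Z$. The preimage $E'\subseteq E_v$ of $\pi_1^t(Z)$ has bounded index, and $E'\cap P_e=I_v$ for all $e$.

By Lemma 2.2.3, the subgroup $I_v$ has a complement in $E'$, necessarily of index at most $N$. Let $U^1$ be the intersection of its conjugates in $E_v$. This is a normal subgroup of bounded index, and it meets $I_v$ and all $P_e$ trivially. It is the tame fundamental group of a cover $Z^1\to X_v$ with the same wild ramification as $Y_v$. So $Z^1$ is hyperbolic, with bounded Euler characteristic.

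Next we equalize the tame indices. Let $U^2$ be the kernel of $U^1\to H_1(U^1,\mathbf Z/\ell)$, and let $Z^2$ be the corresponding curve. The group $H_1(U^1,\mathbf Z/\ell)$ has bounded rank, and this rank is at least two. Hence $U^2$ has bounded index, and every puncture of $Z^1$ has at least two preimages in $Z^2$.

Write $U^2\cap E_e=T_e^{m_e}$. The numbers $m_e$ are bounded and prime to $p$, so we can choose a common multiple $m$ which is prime to $p$ and depends only on $g,n,p,N$. For a puncture $z$ of $Z^2$, let $m_z$ be the corresponding number $m_e$. It depends only on the puncture of $X_v$ below $z$.

Choose generators $\gamma_z\in H_1(U^2,\mathbf Z/m)$ of the inertia groups, so that the only relation among them is $\sum\gamma_z=0$. Let $U_v$ be the intersection of the kernels of all homomorphisms
$$f\colon U^2\to\mathbf Z/m\qquad\text{with}\qquad f(\gamma_z)\in m_z\mathbf Z/m\mathbf Z\ \text{ for all } z.$$
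This subgroup is normal in $E_v$ and has bounded index.

Given $z$, choose $z'\neq z$ over the same puncture of $X_v$. There is such an $f$ with $f(\gamma_z)=m_z$ and $f(\gamma_{z'})=-m_z$, vanishing on the other inertia generators. So $\gamma_z$ has order exactly $m/m_z$ in $U^2/U_v$. This says that $U_v\cap E_e=T_e^m$. ∎

### 3.3. Gluing

**Theorem 3.3.1.** *There is a number $B=B(g,n,p,N)$ such that $Y$ has the same wild ramification as a connected Galois cover of $X$ of degree at most $B$.*

*Proof.* We glue free actions, as in the proof that the fundamental group of a finite graph of finite groups is virtually free [Se2, II, §2.6].

Let $d$ be a bounded common multiple of the indices $[E_v:U_v]$. It is also a multiple of each $[E_e:T_e^m]$. For one vertex $v$ in each $G$-orbit, choose a set of $d$ elements with a free action of $E_v/U_v$. Twisting it by the torsor $\widetilde V_v$ gives a cover of $V_v/D_v$ of degree $d$. In the same way, a free $E_e/T_e^m$-set of $d$ elements gives a cover of $A_e/D_e$.

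These open sets cover $X^{\rm an}$, and no three of them meet. By Lemma 3.1.1(b), the components of their pairwise intersections correspond to the $G$-orbits of ends of edges. Over such a component, both covers come from free $E_e/T_e^m$-sets of $d$ elements, by Proposition 3.2.1. So they are isomorphic there, and we may glue them to a cover $Y'\to X^{\rm an}$ of degree $d$. It is algebraic, by the $p$-adic Riemann existence theorem [Lü].

We claim that $R_x(Y')=R_x(Y)$ for all $x\in X^{\rm an}$. If $x\in A_e/D_e$, then the pro-$p$ group $P_{\mathcal H(x)}$ maps into $P_e$. As $P_e$ injects into both $D_e$ and $E_e/T_e^m$, the claim holds at $x$.

Any other point $x$ lies below a vertex $v$, or below a disc attached to $v$. In the first case, the image of $P_{\mathcal H(x)}$ in $E_v$ acts trivially on $\widetilde Y_v$. In the second case it fixes a point of $\widetilde Y_v$. Since $E_v/I_v$ acts freely on $\widetilde Y_v$, the image lies in $I_v$ in both cases. As $I_v$ injects into both $D_v$ and $E_v/U_v$, the claim follows.

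The Galois closure of $Y'$ has the same groups $R_x$, and its degree is at most $d!$. ∎

Let $X_N\to X$ be the compositum of all connected Galois covers of degree at most $B$. It is finite, because $\pi_1(X)$ is topologically finitely generated, and it corresponds to a characteristic subgroup. We enlarge $B$, if necessary, so that $X_N$ has genus at least two.

**Corollary 3.3.2.** *Every $G$-cover $Y\to X$ with $w(Y/X)\leq N$ is tame over $X_N$.* ∎

### 3.4. De Jong covering spaces

A de Jong covering space of $X^{\rm an}$ is an étale map which, locally on the Berkovich space, is a disjoint union of finite covers [dJ1]. The definitions of $R_x$, of $w$ and of tameness apply to it without change.

**Corollary 3.4.1.** *Suppose that $X$ is projective. Let $W\to X^{\rm an}$ be a de Jong covering space which is a torsor under a discrete group $\Gamma$. If $w(W/X)\leq N$, then $W$ is tame over $X_N$. This holds in particular if all finite $p$-subgroups of $\Gamma$ have order at most $N$.*

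*Proof.* Using the stars and edges of a sufficiently fine skeleton, cover $X^{\rm an}$ by finitely many connected open sets $O_i$, no three of which meet, such that $W|_{O_i}$ is a disjoint union of copies of one connected finite Galois cover $W_i$. Let $d$ be a common multiple of the degrees of the $W_i$, and take $d/\deg W_i$ copies of $W_i$ over $O_i$.

Over a component of $O_i\cap O_j$, all connected components of $W$ are isomorphic, and both of our covers are unions of copies of them. So they glue to a finite cover of $X$ with the same wild ramification as $W$. Apply Corollary 3.3.2 to its Galois closure. ∎

## 4. Covers of smooth varieties

In this section we prove Theorems 1 and 3. We use fibrations by curves to treat a dense open subset, and then an alteration to pass to the whole variety.

### 4.1. Descent to a tamely closed field

**Lemma 4.1.1.** *Let $X$ be a geometrically connected variety over a non-archimedean field $F$, and let $x\in X(F)$. Let $Y_1,Y_2$ be covers of $X$ whose fibres over $x$ are split. Then every morphism between them over $C_F$ is defined over $F$.*

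*Proof.* Such a morphism is determined by its effect on the geometric fibres over $x$, and the Galois group of $F$ acts trivially on these. ∎

If $F$ is tamely closed, the lemma applies to all tame covers. The next statement is a form of the familiar tameness of the Galois action in the semistable case (compare [Ki]).

**Proposition 4.1.2.** *Let $F$ be tamely closed, and let $X$ be a hyperbolic $F$-curve with a stable marked model $\mathcal X$ over $\mathcal O_F$. Every tame $G$-cover $Y$ of $X_{C_F}$ is the base change of a tame $G$-cover of $X$.*

*Proof.* We may assume that $Y$ is connected. Replacing it by the compositum of its finitely many Galois conjugates, we may also assume that it is Galois over $X$, with group $\Pi$ an extension of $P_F$ by $G$.

Lemma 3.1.1, with $N=1$, shows that all stabilizers of $G$ on $\mathcal Y_k$ have order prime to $p$. It also shows that $Y_v\to X_v$ is a tame $D_v$-cover, so each $X_v$ is hyperbolic. Hence the semistable curve $\mathcal Y/G$ is stable, and equals the base change of $\mathcal X$. As $P_F$ acts trivially on $k$, the group $\Pi$ acts on $\mathcal Y_k$ by automorphisms over $\mathcal X_k$.

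Let $\Pi_v\subseteq\Pi$ be the subgroup fixing $Y_v$ pointwise. The group $G$ is transitive on the components over $X_v$, and $\operatorname{Aut}(Y_v/X_v)=D_v$. So $\Pi_v\to P_F$ is an isomorphism, and $\Pi_v$ is pro-$p$.

If $v'$ is adjacent to $v$, then $\Pi_v$ acts on $Y_{v'}$ through the stabilizer in $D_{v'}$ of a puncture. This stabilizer has order prime to $p$, so $\Pi_v\subseteq\Pi_{v'}$. By connectedness, every $\Pi_v$ equals the kernel $\Pi_0$ of the action on $\mathcal Y_k$. Thus $\Pi=G\times\Pi_0$, and $\Pi_0$ descends $Y$ to a $G$-cover of $X$.

To see that this cover is tame, take $x\in X(F')$, a geometric point $y$ over $x$, and $\sigma\in P_{F'}$. Then $\sigma(y)=gy$ for some $g\in G$ of $p$-power order. The points $y$ and $\sigma(y)$ have the same specialization in $\mathcal Y_k$. So $g$ fixes this specialization, and $g=1$. ∎

### 4.2. Taming over a dense open subset

From now on $K$ is a finite extension of $\mathbf Q_p$, we put $C=C_K$, and $X$ is a smooth geometrically connected $K$-variety.

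**Proposition 4.2.1.** *Fix $N$. After a finite extension of $K$, there is an étale map $U\to X$, with $U$ geometrically connected and $U(K)\neq\varnothing$, which has the following property. For every finite group $G$ and every $G$-cover $Y$ of $X_C$ with $w\leq N$, the pullback of $Y$ to $U_C$ is the base change of a tame $G$-cover of $U_{K^t}$.*

*Proof.* The property is preserved by enlarging $K$ and by replacing $U$ with an étale $U$-scheme. We make such changes freely. We argue by induction on $\dim X$, the case of dimension zero being clear.

After shrinking $X$, there is an elementary fibration $X\to S$ [SGA4, XI, §3]. We may assume that its fibres have type $(g,n)$ with $n\geq3$. After an étale base change on $S$, the cover of the geometric generic fibre from Corollary 3.3.2 spreads out to a cover $X'\to X$, and we can arrange that

- $X'$ is the complement of disjoint sections in a smooth proper $S$-curve;
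- the $\ell$-torsion of the Jacobian of this curve is constant;
- $X'\to S$ has a section $e$.

The fundamental groups of the geometric fibres of $X\to S$ are locally constant. So $X'\to X$ is the cover of Corollary 3.3.2 on every geometric fibre.

Moreover, for every non-archimedean field $F'$ and every $s\in S(F')$, the curve $X'_s$ has a stable marked model over $\mathcal O_{F'}$. Indeed, the moduli space of pointed curves with level $\ell$ structure has a compactification which is a proper $\mathbf Z[1/\ell]$-scheme carrying a stable curve [dJ2, 2.24].

Let $S'\to S$ be given by the induction hypothesis, and let $s_0\in S'(K)$. Put $U=X'\times_SS'$, $u_0=e(s_0)$ and $F=K^t$. The point $u_0$ gives a decomposition
$$\pi_1(U_F)=\pi_1(U_C)\rtimes P_K .$$
Let $\rho\colon\pi_1(U_C)\to G$ correspond to the pullback of $Y$.

The group $\pi_1(U_C)$ is generated by the geometric fundamental groups of the fibre $U_{s_0}$ and of the section $e(S')$. On each of these, $Y$ descends to a tame $G$-cover over $F$. For the section, this is the induction hypothesis. For the fibre, it follows from Corollary 3.3.2 and Proposition 4.1.2. Both descended covers are split at $u_0$, so the restriction of $\rho$ to either subgroup is $P_K$-invariant.

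Hence $\rho$ is $P_K$-invariant, and extends to $\pi_1(U_F)$ trivially on $P_K$. We obtain a $G$-cover $Y_F$ of $U_F$ which is split at $u_0$. By Lemma 4.1.1, the cover $e^*Y_F$ is the tame model on $S'_F$.

It remains to show that $Y_F$ is tame. Let $F'\supseteq F$ be tamely closed, and let $u\in U(F')$ have image $s\in S'(F')$. On the curve $U_s$, the cover $Y_F$ is split at $e(s)$. Over $C_{F'}$ it is tame, by Corollary 3.3.2; here we use that $B$ does not depend on the curve or the field. By Proposition 4.1.2 and Lemma 4.1.1, it is isomorphic to a tame cover of $U_s$. In particular, it is split at $u$. ∎

### 4.3. Passing to a finite étale cover

**Proposition 4.3.1.** *Let $U\to X$ be étale with $U$ non-empty. Let $\mathscr C$ be the class of connected Galois covers of $X$ which are tame over $U$. Then there is a member of $\mathscr C$ over which all members of $\mathscr C$ are tame.*

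*Proof.* Take a Galois closure of $U$ over an affine open subset of $X$, and an equivariant compactification of it over $\mathcal O_K$. De Jong's theorem on Galois alterations [dJ3, Theorem 5.13 and Corollary 5.15] then gives the following data:

- a regular integral scheme $\mathcal Z$, proper and flat over $\mathcal O_K$, with an action of a finite group $H$;
- an $H$-stable strict normal crossings divisor $\Delta$ containing the special fibre;
- an $H$-invariant map $Z=\mathcal Z\setminus\Delta\to X$ which factors through $U$ and is an $H$-cover over a dense open subset $X_0\subseteq X$.

Let $Y\in\mathscr C$ have group $G$, and let $\mathcal W$ be the normalization of $\mathcal Z$ in $Y\times_XZ$. It carries an action of $G\times H$. The map $\mathcal W\to\mathcal Z$ is tamely ramified at the generic points of $\Delta$. For horizontal components this is automatic, and for vertical ones it holds because $Y$ is tame over $U$.

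By Abhyankar's lemma [SGA1, XIII, 5.2–5.3], étale locally on $\mathcal Z$ the scheme $\mathcal W$ is a disjoint union of quotients of Kummer covers of invertible degree, branched along $\Delta$. This has two consequences. First, the stabilizers in $G$ of geometric points of the special fibre of $\mathcal W$ have order prime to $p$. Second, the reduced preimage of each stratum of $\Delta$ is finite étale over that stratum.

For $h\in H$, let $\Phi_h(Y)$ be the locus of geometric points $\bar z$ of the special fibre of $\mathcal Z$ such that $h$ fixes every point of $\mathcal W$ over $\bar z$. By the second consequence, $\Phi_h(Y)$ is a union of connected components of the intersections of the fixed scheme $\mathcal Z^h$ with the strata. These components are finite in number and independent of $Y$. So the family $(\Phi_h(Y))_{h\in H}$ takes only finitely many values. Choose $Y_1,\dots,Y_r\in\mathscr C$ realizing all of them, and let $X'\in\mathscr C$ be their compositum.

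Let $x\in X_0(F')$ and $\sigma\in P_{F'}$. Choose a geometric point $z$ of $Z$ over $x$, with specialization $\bar z$, and write $\sigma(z)=hz$. For a point $y$ of $\mathcal W$ over $z$ we have $\sigma(y)=(g,h)y$, where $g$ has $p$-power order. The element $(g,h)$ fixes the specialization of $y$. By Lemma 2.2.1,
$$\sigma\in R_x(Y)\iff\bar z\in\Phi_h(Y).$$
Hence $R_x(Y)=R_x(Y_i)$ for some $i$, and so $R_x(X')\subseteq R_x(Y)$.

Finally, $X_0(F')$ is dense in $X(F')$ because $X$ is smooth, and the fibres of a cover are locally constant on $X(F')$. So the inclusion holds for all $x\in X(F')$. ∎

### 4.4. Main result

**Theorem 4.4.1.** *Let $X$ be a smooth geometrically connected variety over a finite extension $K$ of $\mathbf Q_p$, and let $N\geq1$. There are a finite extension $L/K$ and a connected Galois cover $X'\to X_C$ with the following property. For every finite group $G$ and every $G$-cover $Y\to X_C$ with $w(Y/X_C)\leq N$:*

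(a) *$Y$ is tame over $X'$;*

(b) *$Y$ is defined, as a $G$-cover, over a finite tamely ramified extension of $L$.*

*Proof.* Let $L$ and $U\to X_L$ be given by Proposition 4.2.1. After enlarging $L$ and replacing $U$, we may assume that $U$ is an $H$-cover of an open subset $X_1\subseteq X_L$. Put $F=L^t$.

The pullback of $Y$ has a tame model $W$ over $U_F$. For $h\in H$, the cover $h^*W$ is also tame. By Lemma 4.1.1, the descent datum of $W_C$ relative to $U\to X_1$ is defined over $F$. So $Y|_{X_1}$ descends to a $G$-cover of $X_{1,F}$ which is tame over $U_F$. This cover extends to $X_F$, because it does so over $C$.

The resulting cover comes from a $G$-cover $Y_{L'}$ of $X_{L'}$, for some finite tame extension $L'/L$. This proves (b).

As $L'/L$ is tame, the composite cover $Y_{L'}\to X_{L'}\to X_L$ is tame over $U$. So is its Galois closure. Proposition 4.3.1 provides a Galois cover of $X_L$, independent of $Y$, over which this Galois closure is tame. A connected component $X'$ of its base change to $C$ satisfies (a). ∎

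**Corollary 4.4.2.** *Let $a\geq0$. Let $M\subseteq\overline{\mathbf Q}$ be the compositum of the fields of moduli of all connected covers of $\mathbf P^1\setminus\{0,1,\infty\}$ whose monodromy group has order not divisible by $p^{a+1}$. Then the wild inertia groups of $\operatorname{Gal}(M/\mathbf Q)$ at $p$ are finite.*

*Proof.* This class of covers is stable under conjugation, so $M/\mathbf Q$ is Galois. The Galois closure of each such cover satisfies $w\leq p^a$. Let $L$ be given by Theorem 4.4.1 for $N=p^a$. By part (b), the open subgroup $P_L$ of $P_{\mathbf Q_p}$ fixes the isomorphism class of each Galois closure, together with its group action. It therefore fixes the classes of all their quotients, and so acts trivially on $M$. ∎

**Corollary 4.4.3.** *In Theorem 4.4.1, suppose that $X$ is a curve and that $Y$ is connected of genus at least two. Then the compactification $\overline Y$ has a model with stable reduction over a tamely ramified extension of $L$.*

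*Proof.* Let $Y'\to Y$ be the maximal abelian cover of exponent $\ell$ which is unramified at the punctures. It is Galois over $X_C$, and $w(Y'/X_C)=w(Y/X_C)$. By Theorem 4.4.1(b), it is defined as a Galois cover over a tame extension $L'/L$, and we may assume that $\mu_\ell\subseteq L'$. For the induced model of $\overline Y$, the $\ell$-torsion of the Jacobian is rational over $L'$. So the Jacobian has semistable reduction by Raynaud's criterion [SGA7, IX, 4.7], and $\overline Y$ has stable reduction by [DM, Theorem 2.4]. ∎
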